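\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{P\'olya's conjecture for the fractional Laplacian in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all Dirichlet eigenvalues of the fractional Laplacian in a
$d$-dimensional ball satisfy P\'olya's inequality for every order
$\alpha\in(0,2]$ if and only if $d\geq 4$. The proof identifies the eigenvalues
with powers of the zeros of a solution to a Bessel equation of variable order.
\end{abstract}

\maketitle

\section{Main results and discussion}\label{sec:i}

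Let $0<\alpha\leq 2$ and let $B=B^{(d)}$ be the unit ball of $\R^d$. We study the
operator $(-\Delta)^{\alpha/2}$ in $B$ with zero exterior condition, given by the form
\[
 \mathcal{E}(u)=(2\pi)^{-d}\int_{\R^d}|\xi|^\alpha|\hat u(\xi)|^2\,d\xi,
 \qquad u\in H^{\alpha/2}(\R^d),\quad u=0 \text{ on } B^c.
\]
Its eigenvalues $\lambda_1<\lambda_2\leq\ldots$, repeated according to multiplicity,
obey Weyl's law $\lambda_n\sim(n/w_d)^{\alpha/d}$, where
$w_d=2^{-d}\Gamma(\frac d2+1)^{-2}$, see \cite{BG}. P\'olya's conjecture, posed for
$\alpha=2$ and arbitrary domains, says that the Weyl term is a lower bound.
For the ball it reads
\begin{equation}\label{eq:P}
 \lambda_n\geq (n/w_d)^{\alpha/d},\qquad n=1,2,\ldots.
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:polya}
{\rm (a)} If $d\geq4$, then \eqref{eq:P} holds for every $\alpha\in(0,2]$.

{\rm (b)} If $d=2$ or $d=3$, then there is $\alpha_d\in(0,2)$ such that \eqref{eq:P}
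holds if and only if $\alpha\geq\alpha_d$.
\end{thm}

For $\alpha=2$, P\'olya \cite{Polya} proved his conjecture for tiling domains. The
case of balls was settled much later by Filonov, Levitin, Polterovich and Sher
\cite{FLPS}. For $\alpha<2$ the known results are negative. Kwa\'snicki, Laugesen and
Siudeja \cite{KLS} showed that \eqref{eq:P} fails for every $n$ when $d=1$, and for
$n=1$ when $d=2$ and $\alpha<0.984$. We know of no earlier example of a domain in
which P\'olya's inequality holds for all $n$ and some $\alpha<2$.

Since $\lambda_n^{1/\alpha}$ increases with $\alpha$ \cite{CS}, the inequality
\eqref{eq:P} becomes stronger as $\alpha$ decreases. Thus part (a) strengthens the
Dirichlet theorem of \cite{FLPS} for $d\geq4$. We prove it in the limiting case
$\alpha=0$, that is, for the logarithmic Laplacian of \cite{CW}.

Dyda \cite{Dyda} computed the fractional Laplacian of $(1-|x|^2)_+^p$, and used the
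result to estimate $\lambda_1$ and the lowest antisymmetric eigenvalue. He also found
that the latter equals $\lambda_1$ in dimension $d+2$. That it equals $\lambda_2$ was
proved in \cite{FFTW} and \cite{BBDG}. By \cite{DKK}, the whole spectrum in $B^{(d)}$
consists of the radial eigenvalues in dimensions $N=d+2\ell$, $\ell=0,1,\ldots$, and
each of them can be bounded numerically. For the interval there are precise asymptotic
formulae, see \cite{Zhang} and the references therein.

The general bounds are too weak for \eqref{eq:P}. The Berezin--Li--Yau inequality
\cite{Laptev} loses the factor $d/(d+\alpha)$. The bracketing of \cite{KW} brings in
Neumann eigenvalues, which asymptotically lie below the Weyl term. Two-term asymptotics
\cite{FG}, \cite{Ivrii} concern large $n$ only. What is needed is an estimate uniform
in $N$ and $n$. We obtain it from an exact description of the radial eigenvalues.

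Throughout the paper $s=\alpha/2$ and $\nu=N/2-1$. We put
$\psi_s(x)=(x^s-1)/s$ and $\psi_0(x)=\log x$, and for $0\leq s<1$ we let
\begin{equation}\label{eq:Theta}
 \gamma_s(x)=\frac{x}{x-1}-\frac{x^s}{\psi_s(x)},\qquad
 \Theta_s(z)=\frac2\pi\int_0^{\pi/2}\gamma_s\Big(\frac{z^2}{\sin^2\phi}\Big)\,d\phi.
\end{equation}

\begin{thm}\label{thm:ode}
Let $N\geq4$ and $0<\alpha<2$. There is a nondecreasing $C^1$ function
$\mu\colon(0,\infty)\to[\nu-1+s,\nu]$ with the following property. The radial
eigenvalues in $B^{(N)}$ are $r_1^\alpha<r_2^\alpha<\ldots$, where $r_n$ are the
positive zeros of the solution of
\begin{equation}\label{eq:ode}
 y''+\frac{2\mu(r)+1}{r}\,y'+y=0,\qquad y(0)=1.
\end{equation}
The function $\mu$ solves the equation \eqref{eq:fix} below, and
\begin{equation}\label{eq:mubounds}
 \Theta_s\Big(\frac{\mu(r)}{r}\Big)\leq\nu-\mu(r)\leq
 \Theta_s\Big(\frac{\mu(r)+3/4}{r}\Big),\qquad r>0.
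\end{equation}
\end{thm}

For constant $\mu=\nu$, \eqref{eq:ode} is the equation for $r^{-\nu}J_\nu(r)$, and its
zeros $j_{\nu,n}$ give the spectrum for $\alpha=2$. So the nonlocal operator merely
lowers the order of the Bessel equation, by an amount which \eqref{eq:mubounds}
determines up to $O(1/\nu)$. This leads to the following estimate.

\begin{cor}\label{cor:bessel}
Let $0<\alpha\leq2$. The $n$th radial eigenvalue in $B^{(N)}$ is at least
$j_{\nu-5/8,\,n}^{\,\alpha}$ if $N\geq6$, and at least $j_{\nu-0.68,\,n}^{\,\alpha}$
if $N=4$ or $N=5$.
\end{cor}

Several of our tools have a history. The quotient $\psi_s(x)/(x-1)$ underlies
Kwa\'snicki's analysis of the half-line \cite{Kw}. Realising a weight as the spectral
measure of a string is Krein's idea, see \cite{DM}. The identity \eqref{eq:lax} is of
the kind met in isomonodromic deformations \cite{TW}. For constant $\mu$,
Lemma~\ref{lem:ric} gives bounds for ratios of Bessel functions of the type in
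\cite{Amos}. The passage from Bessel zeros to a lattice count is taken from
\cite{FLPS}, although our count is different. We do not determine $\alpha_2$ and
$\alpha_3$, and we make no claim about domains other than balls.

In Section~\ref{sec:radial} we reduce the problem to radial functions, and in
Section~\ref{sec:ode} we prove Theorem~\ref{thm:ode}. Section~\ref{sec:lower} contains
the proof of Corollary~\ref{cor:bessel}. The two parts of Theorem~\ref{thm:polya} are
proved in Sections~\ref{sec:count} and~\ref{sec:low}.

\section{Reduction to radial functions}\label{sec:radial}

The \emph{index} of a quadratic form is the largest dimension of a subspace on which it
is negative definite. For $0\leq s\leq1$ and $k>0$ let $\cN_s(k)$ be the index of
$\int\psi_s(|\xi|^2)|\hat u(\xi)|^2\,d\xi$ on $C_c^\infty(kB)$. The space
$C_c^\infty(B)$ is dense in the domain of $\mathcal{E}$. Hence, by scaling,
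$\cN_s(k)=\#\{n:\lambda_n<k^\alpha\}$ for $s>0$, and \eqref{eq:P} is equivalent to
\begin{equation}\label{eq:PN}
 \cN_s(k)\leq w_dk^d,\qquad k>0.
\end{equation}

Let $PW_k$ be the space of Fourier transforms of even functions in $C_c^\infty(-k,k)$.
By the Paley--Wiener theorem, in every dimension the Fourier transforms of radial
functions in $C_c^\infty(kB)$ are exactly the functions $F(|\xi|)$ with $F\in PW_k$.
Let $Z_{s,\nu}(k)$ be the index on $PW_k$ of
\[
 Q_{s,\nu}(F)=\int_0^\infty\psi_s(\xi^2)|F(\xi)|^2\xi^{2\nu+1}\,d\xi .
\]
For $s>0$ this is the number of radial eigenvalues in $B^{(N)}$ smaller than $k^\alpha$.

Let $d\geq2$, and let $m_\ell$ be the dimension of the space of spherical harmonics of
degree $\ell$ in $\R^d$. Expanding in spherical harmonics and using Bochner's relation,
as in \cite{DKK}, we get
\begin{equation}\label{eq:split}
 \cN_s(k)=\sum_{\ell\geq0}m_\ell\, Z_{s,\,\ell+d/2-1}(k).
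\end{equation}
Finally, $\psi_s(x)=\int_1^xt^{s-1}dt$ increases with $s$ for every $x>0$. Therefore
$\cN_s$ and $Z_{s,\nu}$ are nonincreasing in $s\in[0,1]$.

\section{The differential equation}\label{sec:ode}

In this section $\nu\geq1$ and $0\leq s<1$. Let $W(x)=\psi_s(x)/(x-1)$, so that $W>0$
and $-xW'/W=\gamma_s$. The function $\gamma_s(x)/x$ is analytic off $(-\infty,0]$. It is
$O(1/|x|)$ at infinity and $o(1/|x|)$ at zero. Cauchy's formula gives
\begin{equation}\label{eq:eta}
 \gamma_s(x)=\int_0^\infty\frac{x}{x+a}\,\eta(da),\qquad
 \eta(da)=\frac{s\sin\pi s}{\pi(a^s+a^{-s}-2\cos\pi s)}\,\frac{da}{a},
\end{equation}
where for $s=0$ we have $\eta(da)=(\log^2a+\pi^2)^{-1}da/a$. The total mass of $\eta$ is
$\gamma_s(\infty)=1-s$. By \eqref{eq:Theta},
\begin{equation}\label{eq:Theta2}
 \Theta_s(z)=\int_0^\infty\frac{z}{\sqrt{z^2+a}}\,\eta(da).
\end{equation}

Let $\cM$ be the set of nondecreasing functions $\mu\colon(0,\infty)\to[\nu-1+s,\nu]$
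such that
\[
 b(r)=\frac{2\mu(r)+1}{r}
\]
is nonincreasing. The two monotonicity conditions give a local Lipschitz bound. Thus
$\cM$ is a nonempty convex set, compact for locally uniform convergence.

For $\mu\in\cM$ we put $m(r)=\exp\int_1^rb$, and we let $\varphi(r)=\varphi(r,x)$ solve
\[
 \varphi''+b\varphi'+x\varphi=0,\qquad\varphi(0)=1.
\]
Primes denote derivatives in $r$. To construct $\varphi$, we iterate the equation
$\varphi(r)=1-x\int_0^rm(t)^{-1}\int_0^tm\varphi\,dt$. Since $m$ increases, this shows
that $\varphi$ is entire in $x$, that $|\varphi|\leq\cosh(r\sqrt{|x|})$, and that
$\varphi'=O(r)$ near zero. For $x>0$ the function $x\varphi^2+\varphi'^2$ is
nonincreasing, so $|\varphi|\leq1$. Since $b\geq1/r$, every solution bounded near zero
is a multiple of $\varphi$.

For $x=-a<0$ the solution $\varphi$ is increasing and unbounded. Up to a factor there is
exactly one positive decreasing solution, namely
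$v=\varphi\int_r^\infty(m\varphi^2)^{-1}$. The positive functions
$\kappa_-=\varphi'/\varphi$ and $\kappa_+=-v'/v$ satisfy
\begin{equation}\label{eq:ric}
 \kappa_-'=a-\kappa_-^2-b\kappa_-,\qquad \kappa_+'=\kappa_+^2-b\kappa_+-a.
\end{equation}
We define
\[
 \Pi_a=\frac{\kappa_+-\kappa_-}{\kappa_++\kappa_-},\qquad
 \sigma_a=\frac1{\kappa_++\kappa_-}.
\]

\begin{lem}\label{lem:ric}
If $\mu\in\cM$ and $a>0$, then $\sigma_a\leq a^{-1/2}$, $\Pi_a(0+)=1$, and
\begin{gather}
 \frac{\mu}{\sqrt{\mu^2+ar^2}}\leq\Pi_a\leq
 \frac{\mu+3/4}{\sqrt{(\mu+3/4)^2+ar^2}},\label{eq:Pi1}\\
 0\leq-r\Pi_a'\leq1-\Pi_a^2.\label{eq:Pi2}
\end{gather}
\end{lem}

\begin{proof}
Let $R_c=c+\sqrt{c^2+ar^2}$. We claim that
\begin{equation}\label{eq:four}
 R_\mu\leq r\kappa_+\leq R_{\mu+1/2},\qquad
 \frac{ar^2}{R_{\mu+1}}\leq r\kappa_-\leq\frac{ar^2}{R_{\mu+1/2}}.
\end{equation}
By \eqref{eq:ric}, these four inequalities are equivalent, respectively, to
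\begin{equation}\label{eq:four2}
 (r\kappa_+)'\geq0,\qquad\kappa_+'\leq0,\qquad(\kappa_-/r)'\leq0,\qquad\kappa_-'\geq0.
\end{equation}
Note that $R_\mu$ and $R_{\mu+1}$ are nondecreasing in $r$, while $R_{\mu+1/2}/r$ is
nonincreasing. Hence, if one of the bounds for $\kappa_+$ fails at $r_0$, it fails on
$[r_0,\infty)$. If one of the bounds for $\kappa_-$ fails at $r_0$, it fails on $(0,r_0]$.

Suppose that the first inequality fails. Then $r\kappa_+$ decreases on $[r_0,\infty)$
and $(r\kappa_+)'\leq r\kappa_+^2-ar\to-\infty$, which contradicts $\kappa_+>0$. If the
second fails, then $\kappa_+$ blows up at a finite $r$. If the third fails, then
$\omega=\kappa_-/r$ increases on $(0,r_0]$, and there
\[
 r\omega'=a-r^2\omega^2-(2\mu+2)\omega\geq r_0\,\omega'(r_0)>0.
\]
So $\omega<0$ near zero, which is impossible. If the fourth fails, then $\kappa_-$
decreases on $(0,r_0]$, contrary to $\kappa_-(0+)=0$. This proves \eqref{eq:four}.

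We have $\Pi_a=\tanh(\frac12\log(\kappa_+/\kappa_-))$ and
$\log(R_c/\zeta)=\arsinh(c/\zeta)$, where $\zeta=r\sqrt a$. By \eqref{eq:four} and the
concavity of $\arsinh$,
\[
 \arsinh\frac{\mu}{\zeta}+\arsinh\frac{\mu+1/2}{\zeta}\leq\log\frac{\kappa_+}{\kappa_-}
 \leq2\arsinh\frac{\mu+3/4}{\zeta}.
\]
This gives \eqref{eq:Pi1} and $\Pi_a(0+)=1$. By \eqref{eq:four2}, the derivative of
$\log(\kappa_+/\kappa_-)$ lies in $[-2/r,0]$, which gives \eqref{eq:Pi2}. Finally,
$\kappa_+\geq R_\mu/r\geq\sqrt a$.
\end{proof}

\begin{lem}\label{lem:fix}
There is $\mu\in\cM$ such that
\begin{equation}\label{eq:fix}
 \mu(r)=\nu-\int_0^\infty\Pi_a(r)\,\eta(da),\qquad r>0.
\end{equation}
It is of class $C^1$ and satisfies \eqref{eq:mubounds}, $0\leq r\mu'\leq1$ and
$\mu(\infty)=\nu$.
\end{lem}

\begin{proof}
Denote the right-hand side of \eqref{eq:fix} by $T\mu$. By Lemma~\ref{lem:ric}, $T\mu$
is a nondecreasing $C^1$ function with values in $[\nu-1+s,\nu]$. Moreover,
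\[
 \int(\Pi_a-r\Pi_a')\,\eta(da)\leq\max_{0\leq t\leq1}(t+1-t^2)=\frac54<\nu+\frac12,
\]
which means that $(2T\mu+1)/r$ is nonincreasing. Thus $T$ maps $\cM$ into $\cM$.

Let $\mu_j\to\mu$ in $\cM$. By \eqref{eq:ric} and \eqref{eq:four}, the corresponding
functions $\kappa_\pm$ are locally bounded and equicontinuous. Their limit points solve
\eqref{eq:ric} and satisfy \eqref{eq:four}. So they come from a solution bounded near
zero and from a positive decreasing solution, and hence they equal the functions
$\kappa_\pm$ of $\mu$. By dominated convergence $T$ is continuous, and the
Schauder--Tychonoff theorem yields a fixed point. Its remaining properties follow from
\eqref{eq:Theta2}, \eqref{eq:Pi1} and \eqref{eq:Pi2}.
\end{proof}

From now on $\mu$ is this fixed point. Let $L=-m^{-1}\frac{d}{dr}m\frac{d}{dr}$ be the
self-adjoint operator in $L^2((0,\infty),m\,dr)$ with the form $\int|f'|^2m\,dr$. Let
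$\cF f(x)=\int_0^\infty f(r)\varphi(r,x)m(r)\,dr$. The next lemma is the reason for
imposing \eqref{eq:fix}.

\begin{lem}\label{lem:spec}
For some $C>0$, the transform $\cF$ extends to an isometry into
$L^2((0,\infty),Cx^\nu W(x)\,dx)$ which turns $L$ into multiplication by $x$.
\end{lem}

\begin{proof}
Multiplication by $\sqrt m$ transforms $L$ into $-d^2/dr^2+q$, where
\begin{equation}\label{eq:q}
 q=\frac{b'}2+\frac{b^2}4=\frac{\mu^2-1/4}{r^2}+\frac{\mu'}{r}=O(r^{-2}).
\end{equation}
For $x>0$ let
\[
 E(r,x)=m\,(x\varphi^2+\varphi'^2+b\varphi\varphi').
\]
Then $E'=mb'\varphi\varphi'$. Since $b(\infty)=0$ and $b'$ is integrable at infinity,
$E(r,x)\to E_\infty(x)\in(0,\infty)$ as $r\to\infty$, locally uniformly in $x$.

The operator $L$ is nonnegative and has trivial kernel, and $q$ is integrable at
infinity. By the eigenfunction expansion theorem, $\cF$ diagonalises $L$, with spectral
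measure $\sqrt x\,dx/(\pi E_\infty(x))$; see \cite[Chapter~V]{Titchmarsh}, and
\cite{KST} for a singular left endpoint. It remains to find $E_\infty$.

Fix $x>0$ and write $\mathcal Lf=f''+bf'+xf$. For any $C^2$ functions $U$ and $V$,
\begin{equation}\label{eq:UV}
 \mathcal L(U\varphi+V\varphi')=(U''+bU'-2xV')\varphi+\big(2U'+(V'-bV)'\big)\varphi'.
\end{equation}
From \eqref{eq:ric} we get
\[
 \sigma_a'-b\sigma_a=-\Pi_a,\qquad \Pi_a'=2(\kappa_+\kappa_--a)\sigma_a,\qquad
 \Pi_a''+b\Pi_a'=-4a\sigma_a'.
\]
Consequently, for $U=x(1-\Pi_a)/(x+a)$ and $V=2a\sigma_a/(x+a)$ the right-hand side of
\eqref{eq:UV} equals $-2\Pi_a'\varphi'$. For $U=0$ and $V=r$ it equals
$-2x\varphi-2\mu'\varphi'$. We now take
\[
 U=\int\frac{x(1-\Pi_a)}{x+a}\,\eta(da),\qquad V=r+\int\frac{2a\sigma_a}{x+a}\,\eta(da).
\]
Lemma~\ref{lem:ric} and the above identities allow us to differentiate twice under the
integral sign. By \eqref{eq:fix}, the terms with $\varphi'$ cancel, and
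$\mathcal L(U\varphi+V\varphi')=-2x\varphi=\mathcal L(2x\partial_x\varphi)$. Both
$U\varphi+V\varphi'$ and $\partial_x\varphi$ tend to zero as $r\to0$. Hence
\begin{equation}\label{eq:lax}
 2x\partial_x\varphi=U\varphi+V\varphi',\qquad
 2x\partial_x\varphi'=(U'-xV)\varphi+(U+V'-bV)\varphi'.
\end{equation}

As $r\to\infty$, we have $U\to\gamma_s(x)$ by \eqref{eq:eta}. Also $U'\to0$, $V'\to1$
and $bV\to2\nu+1$, and $m\varphi^2$ and $m\varphi'^2$ stay bounded. All this is locally
uniform in $x>0$. Thus \eqref{eq:lax} gives
\begin{align*}
 2x\partial_xE&=m(2U+2-bV)\,x\varphi^2+m(2U+2V'-bV)\,\varphi'^2+o(1)\\
 &=(2\gamma_s(x)+1-2\nu)E+o(1).
\end{align*}
We integrate in $x$ and let $r\to\infty$. Since $\gamma_s=-xW'/W$, we find that
$E_\infty(x)$ is a constant multiple of $x^{1/2-\nu}/W(x)$.
\end{proof}

Let $y=\varphi(\cdot,1)$, and let $r_1<r_2<\ldots$ be the zeros of $y$.

\begin{prop}\label{prop:index}
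We have $Z_{s,\nu}(k)\leq\#\{n:r_n<k\}$. Equality holds if $s>0$ and $N=2\nu+2$ is an
integer.
\end{prop}

\begin{proof}
Let $H_k$ consist of the functions in the form domain of $L$ which vanish on
$[k,\infty)$. By Sturm's theorem, $\#\{n:r_n<k\}$ is the index of
$\int(|f'|^2-|f|^2)m\,dr$ on $H_k$. If $F(\xi)=\cF f(\xi^2)$, then by
Lemma~\ref{lem:spec} and the identity $(x-1)W=\psi_s$,
\begin{equation}\label{eq:forms}
 \int_0^\infty(|f'|^2-|f|^2)\,m\,dr=2C\,Q_{s,\nu}(F).
\end{equation}

Let $F\in PW_k$. Choose smooth $f_\varepsilon\geq0$ supported in $(0,\varepsilon)$ with
$\int f_\varepsilon m=1$. Then $|\cF f_\varepsilon|\leq1$ and $\cF f_\varepsilon\to1$ on
$(0,\infty)$ as $\varepsilon\to0$. The operator $F(\sqrt L)$ is a superposition of the
operators $\cos(t\sqrt L)$, with $t$ in a compact subset of $(-k,k)$. The wave equation
for $L$ has propagation speed one, so $F(\sqrt L)f_\varepsilon\in H_k$ for small
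$\varepsilon$. By Lemma~\ref{lem:spec} these functions converge in the form norm to some
$f\in H_k$ with $\cF f(\xi^2)=F(\xi)$. Now \eqref{eq:forms} gives the inequality.

Conversely, let $s>0$ and $f\in H_k$. Then $F(\xi)=\cF f(\xi^2)$ is even, entire, of
exponential type at most $k$, and bounded on $\R$. So $F(|\xi|)$ is the Fourier
transform of a radial distribution $u$ on $\R^N$ supported in the closure of
$kB^{(N)}$. Since $(1+x)W(x)$ is comparable with $(1+x)^s$, Lemma~\ref{lem:spec} shows
that $u\in H^s(\R^N)$. Such $u$ is an $H^s$ limit of radial functions in
$C_c^\infty(kB^{(N)})$, and \eqref{eq:forms} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ode}]
By Proposition~\ref{prop:index}, for every $k$ the number of radial eigenvalues below
$k^\alpha$ equals the number of zeros $r_n$ below $k$. The properties of $\mu$ were
proved in Lemma~\ref{lem:fix}.
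\end{proof}

\section{Lower bounds for eigenvalues}\label{sec:lower}

In this section $s=0$ and $\Theta=\Theta_0$. By \eqref{eq:Theta2}, $\Theta$ is increasing
and concave. With $\Lambda(t)=\coth t-1/t$, formula \eqref{eq:Theta} reads
\begin{equation}\label{eq:Lang}
 \Theta(z)=\frac12+\frac1\pi\int_0^{\pi/2}\Lambda(\log z-\log\sin\phi)\,d\phi.
\end{equation}
Since $0<\Lambda'\leq1/3$, we have $0<z\Theta'(z)\leq1/6$.

\begin{lem}\label{lem:compare}
Let $\nu\geq1$, $5/8\leq\delta<1$ and $\beta=\nu-\delta$. Suppose that
\[
 \Theta(z_\beta)\leq\delta,\qquad\text{where}\quad
 z_\beta=\frac{\beta+11/12}{\sqrt{\beta(\beta+4/3)}}.
\]
Then $r_n\geq j_{\beta,n}$ for all $n$.
\end{lem}

\begin{proof}
Let $e(r)=\beta-\mu(r)$, so that $e\leq1-\delta\leq3/8$. We put
\[
 \zeta(r)=\frac{\sqrt{\beta(\beta+1-2e)}}{r},\qquad z(r)=\frac{\beta+3/4-e}{r},\qquad
 \varepsilon=z_\beta\Theta'(z_\beta)\in(0,\tfrac16].
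\]
We first show that
\begin{equation}\label{eq:ezeta}
 e\leq\varepsilon(\zeta-1).
\end{equation}
This is clear where $e<-1/6$. Elsewhere $t=\beta+1-2e$ lies in
$[\beta+\frac14,\beta+\frac43]$, and $z/\zeta=(t+\beta+\frac12)/(2\sqrt{\beta t})$. This
function of $t$ is largest at an endpoint. It is the right one, because
$(\beta+\frac14)(\beta+\frac43)>(\beta+\frac12)^2$. So $z\leq z_\beta\zeta$. By
\eqref{eq:mubounds} and concavity,
$e\leq\Theta(z)-\Theta(z_\beta)\leq\varepsilon(z/z_\beta-1)$, and \eqref{eq:ezeta}
follows.

On $(0,r_1)$ we have $y>0>y'$. We consider there the measure
$\varpi(dr)=-yy'r^{2\beta}dr$, and we denote its mass by $I$. Integrating by parts, and
in the second line using \eqref{eq:ode} first, we get
\begin{align*}
 I&=\beta\int_0^{r_1}y^2r^{2\beta-1}dr,\\
 I&=\tfrac12y'(r_1)^2r_1^{2\beta}+\int_0^{r_1}(\beta+1-2e)\,y'^2r^{2\beta-1}dr.
\end{align*}
By the Cauchy--Schwarz inequality $\int\zeta\,d\varpi\leq I$. Therefore
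$\int e\,d\varpi\leq0$ by \eqref{eq:ezeta}. Multiplying \eqref{eq:ode} by
$yr^{2\beta+1}$, we obtain
\[
 \int_0^{r_1}(y'^2-y^2)\,r^{2\beta+1}dr=2\int e\,d\varpi\leq0.
\]
The variational characterisation of $j_{\beta,1}$ now gives $j_{\beta,1}\leq r_1$.

Since $e$ is nonincreasing and $\int e\,d\varpi\leq0$, we have $\mu\geq\beta$ on
$[r_1,\infty)$. By \eqref{eq:q}, $q\geq(\beta^2-\frac14)/r^2$ there. Sturm's comparison
theorem shows that $J_\beta$ has a zero in each interval $(r_n,r_{n+1}]$, and the lemma
follows by induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bessel}]
The function $\Lambda$ is increasing and concave on $[0,\infty)$. The mean values of
$-\log\sin\phi$ over $(0,\frac\pi8)$, $(\frac\pi8,\frac\pi4)$ and
$(\frac\pi4,\frac\pi2)$ are smaller than $1.944$, $0.610$ and $0.111$. By
\eqref{eq:Lang} and Jensen's inequality, for $t\geq0$,
\[
 \Theta(e^t)\leq\tfrac12+\tfrac18\big(\Lambda(t+1.944)+\Lambda(t+0.610)
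 +2\Lambda(t+0.111)\big).
\]
This gives $\Theta(1.19)<0.6248$ and $\Theta(1.71)<0.674$. Furthermore, $z_\beta$
decreases with $\beta$, and $z_{11/8}<1.19$, $z_{0.32}<1.71$. So Lemma~\ref{lem:compare}
applies with
\[
 \delta_\nu=5/8\quad\text{for }\nu\geq2,\qquad
 \delta_\nu=0.68\quad\text{for }1\leq\nu<2.
\]
By Proposition~\ref{prop:index} and the monotonicity in $s$,
\begin{equation}\label{eq:Zbound}
 Z_{s,\nu}(k)\leq Z_{0,\nu}(k)\leq\#\{n:j_{\nu-\delta_\nu,\,n}<k\},
 \qquad 0\leq s\leq1,\quad\nu\geq1.\qedhere
\end{equation}
\end{proof}

\section{Counting the eigenvalues}\label{sec:count}

Fix $k>0$ and let
\[
 G(x)=\frac1\pi\Big(\sqrt{k^2-x^2}-x\arccos\frac xk\Big),\qquad|x|\leq k.
\]
This function is convex and decreases from $k$ to $0$. Let $h$ be its inverse, extended
by $h(t)=-k$ for $t>k$, and let $h_n=h(n-\frac14)$. By \cite[Section~3]{FLPS}, for
$0\leq\beta\leq k$ the function $J_\beta$ has at most $G(\beta)+\frac14$ zeros in
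$(0,k]$. Since also $j_{\beta,1}>\beta$, we have
\begin{equation}\label{eq:flps}
 \beta\geq0\quad\text{and}\quad j_{\beta,n}<k\quad\Longrightarrow\quad\beta\leq h_n.
\end{equation}
With $p=d-1$, an integration by parts gives
\begin{equation}\label{eq:weyl}
 w_dk^d=\frac2{p!}\int_0^kpx^{p-1}G(x)\,dx=\frac2{p!}\int_0^\infty h(t)_+^p\,dt.
\end{equation}
Evaluating $G(11/8)$, we see that $h_1\geq11/8$ if and only if $k\geq k_*$, where
$4.29<k_*<4.3$.

\begin{lem}\label{lem:lattice}
Let $k\geq k_*$, $c=9/8$ and $X=h_1+c$. For every integer $p\geq3$,
\[
 \sum_{n\geq1}(h_n+c)_+^p\leq\int_0^kpx^{p-1}G(x)\,dx+\frac p{12}X^{p-2}.
\]
\end{lem}

\begin{proof}
\emph{Step 1. Summation.} Write $h=k\cos\theta$ and $z=\theta\cot\theta$. Then
\begin{gather*}
 h'=-\frac\pi\theta,\qquad h''=\frac{\pi^2}{k\theta^3\sin\theta},\qquad
 h'''=-\frac{\pi^3(3+z)}{k^2\theta^5\sin^2\theta},\\
 h''''=\frac{\pi^4(15+10z+3z^2+\theta^2)}{k^3\theta^7\sin^3\theta}.
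\end{gather*}
Where $h\geq-c$ we have $\theta<2\pi/3$, so the signs of these derivatives alternate.
Hence the fourth derivative of $F=(h+c)_+^p$ is a nonnegative measure. The
Euler--Maclaurin formula gives
\[
 \sum_{n\geq1}F(n-\tfrac14)\leq\int_{3/4}^\infty F(t)\,dt+\tfrac12F(\tfrac34)
 -\tfrac1{12}F'(\tfrac34).
\]
From now on $\theta=\arccos(h_1/k)$. The right-hand side equals
\[
 \int_0^Xpx^{p-1}\big(G(x-c)-\tfrac14\big)\,dx+pX^{p-1}\frac{\pi}{12\theta}.
\]
So it suffices to prove that $A_p+C_p\geq-1/(12X)$, where
\begin{align*}
 A_p&=\int_X^k\Big(\frac xX\Big)^{p-1}G(x)\,dx-\frac\pi{12\theta},\\
 C_p&=\int_0^X\Big(\frac xX\Big)^{p-1}\big(G(x)-G(x-c)+\tfrac14\big)\,dx.
\end{align*}
We shall see in the next step that $X<k$.

\emph{Step 2. The shape of $G$.} The expansion of $\arccos(1-u)$ gives
\[
 G(k-t)=\frac{2\sqrt2}{3\pi}\,\frac{t^{3/2}}{\sqrt k}\,g\Big(\frac tk\Big),
 \qquad g(u)=1+\frac u{20}+\ldots,
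\]
where all Taylor coefficients of $g$ are positive. From $G(0)=k/\pi$ and $G'(0)=-1/2$ we
get $g(1)<1.061$ and $g'(1)<0.076$. Let $D=k-h_1$ and $u=D/k$. The equation $G(h_1)=3/4$
reads
\begin{equation}\label{eq:D}
 D^3g(u)^2=\frac{81\pi^2}{128}\,k<1.842^3k.
\end{equation}
As $k$ grows, $u$ decreases and $D$ increases. Their values at $k_*$ show that $D>2.9$
and $u<0.69$. Next, $\theta/\pi=-G'(h_1)\geq\frac32G(h_1)/D$, that is,
$\pi/\theta\leq8D/9$. For $0\leq\tau\leq1$ we also have
\begin{equation}\label{eq:Glow}
 G(k-D\tau)=\frac34\tau^{3/2}\,\frac{g(u\tau)}{g(u)}
 \geq\frac34\tau^{3/2}\big(1-0.076\,u(1-\tau)\big).
\end{equation}

\emph{Step 3. Reduction to $p=3$.} By the equality in \eqref{eq:Glow},
\[
 \int_X^kG(x)\,dx\geq\frac{3D}{10g(1)}\Big(1-\frac cD\Big)^{5/2}>0.08D
 >\frac{2D}{27}\geq\frac\pi{12\theta}.
\]
Hence $A_p\geq A_3\geq0$. The function $G(x)-G(x-c)+\frac14$ is increasing. So for some
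$x_0\in[0,X]$ it is negative on $(0,x_0)$ and positive on $(x_0,X)$. It follows that
$C_p\geq(x_0/X)^{p-3}C_3\geq\min(C_3,0)$. Thus $A_p+C_p\geq\min(A_3+C_3,0)$, and it is
enough to show that
\[
 H:=3X^2(A_3+C_3)+\frac X4\geq0.
\]

\emph{Step 4. The case $p=3$.} Let $K=k+c$, so that $X=K-D$. We have
\[
 H=\frac{X^3}4+\int_{h_1}^k3(x+c)^2G(x)\,dx-\frac{\pi X^2}{4\theta}-\Phi+\frac X4,
\]
where $\Phi=\int_{-c}^k3(x+c)^2G-\int_0^k3x^2G$. We use $\int_0^kG=k^2/8$,
$\int_0^kxG=k^3/(9\pi)$ and $G(-t)\leq k/\pi+t/2+t^2/(4k)$ for $0\leq t\leq k$. They give
\[
 \Phi\leq\Phi_1:=\frac{2ck^3}{3\pi}+\frac{3c^2k^2}8+\frac{c^3k}\pi+\frac{c^4}8+0.0106.
\]
By \eqref{eq:Glow}, the integral in $H$ is at least
\[
 \frac9{10}K^2D-\frac97KD^2+\frac12D^3
 -0.0196\,\frac{D^2}k\Big(K^2-\frac{10}9KD+\frac{35}{99}D^2\Big).
\]
Since $2.9<D<0.69k$, the last bracket is smaller than $k^2$. Using
$\pi/\theta\leq8D/9$, we obtain
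\begin{equation}\label{eq:H}
 H\geq\frac{K^3}4-\Phi_1-\frac{13}{180}K^2D-\frac{23}{252}KD^2+\frac{D^3}{36}
 -0.0196\,kD^2+\frac{K-D}4.
\end{equation}
The right-hand side decreases in $D\in[0,K]$.

Let $\rho=k^{1/3}>1.62$. We claim that $D\leq D_1:=1.842\rho-0.1/\rho$. Indeed,
$D_1=1.842\rho(1-\varepsilon)$ with $0<\varepsilon<0.021$, and
$D_1/(10k)\geq3.3\varepsilon$. Hence
\[
 D_1^3\Big(1+\frac{D_1}{10k}\Big)\geq1.842^3k\,(1-3\varepsilon)(1+3.3\varepsilon)
 \geq1.842^3k.
\]
The claim follows from \eqref{eq:D} and $g(u)^2\geq1+u/10$.

We substitute $D_1$ for $D$ in \eqref{eq:H} and expand. The negative powers of $\rho$
have a positive sum. Dropping them and rounding the other coefficients down, we get
$H\geq P(\rho)$, where
\begin{align*}
 P(\rho)={}&0.01126\rho^9-0.13304\rho^7+0.36914\rho^6-0.369\rho^5-0.2994\rho^4\\
 &+0.9604\rho^3-0.3322\rho^2-0.6583\rho+0.464.
\end{align*}
Three divisions by $\rho-1.62$ leave the remainders $0.071\ldots$, $0.714\ldots$ and
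$2.766\ldots$, and a quotient with positive coefficients. Therefore $P(\rho)>0$ for
$\rho\geq1.62$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polya}{\rm(a)}]
We prove \eqref{eq:PN} for $d\geq4$ and $0\leq s\leq1$. Write
$\nu_\ell=\ell+d/2-1\geq1$. We say that $\ell$ belongs to \emph{row} $n$ if
$j_{\nu_\ell-\delta_{\nu_\ell},\,n}<k$. By \eqref{eq:split} and \eqref{eq:Zbound},
$\cN_s(k)$ is at most the sum of $m_\ell$ over all rows and all their elements. We may
assume that the first row is not empty, since otherwise all rows are.

Let $k<k_*$. By \eqref{eq:flps}, only indices with $\nu_\ell<2$ can occur, so $d\leq5$
and $\ell=0$. The second row is empty because $G(0)<7/4$. Thus $\cN_s(k)\leq1$.
Rayleigh's bound $j_{\beta,1}^4>16(\beta+1)^2(\beta+2)$ \cite[\S15.51]{Watson} gives
$k^4>64=1/w_4$ for $d=4$, and $k^5>500>1/w_5$ for $d=5$. So \eqref{eq:PN} holds.

Let $k\geq k_*$. Suppose that row $n$ is not empty, let $\ell$ be its largest element,
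and put $x=\nu_\ell+\frac12$. The contribution of this row is at most
\begin{equation}\label{eq:M}
 m_0+\ldots+m_\ell=\frac{2x}{p!}\prod_{j=1}^{d-2}\Big(x+j-\frac{d-1}2\Big).
\end{equation}
Pairing opposite factors, we bound this by $2f(x)/p!$, where
\[
 f(x)=x^p-\frac{(d-3)^2}4\,x^{p-2}.
\]
If $\nu_\ell\geq2$, then $x\leq h_n+c$ by \eqref{eq:flps}. If $\nu_\ell<2$, then
$h_n+c\geq x-0.055$, and either $d=4$ and $x=\frac32$, or $d=5$ and $x=2$. Here
$1.445^3>3=f(\frac32)$ and $1.945^4>12=f(2)$, respectively. So in all cases
$f(x)\leq(h_n+c)^p$.

For the first row we always have $x\leq X$, because $X\geq5/2$. Hence $f(x)\leq f(X)$.
Altogether,
\[
 \cN_s(k)\leq\frac2{p!}\Big(\sum_{n\geq1}(h_n+c)_+^p-\frac{(d-3)^2}4X^{p-2}\Big).
\]
Since $(d-3)^2/4\geq p/12$, Lemma~\ref{lem:lattice} and \eqref{eq:weyl} complete the
proof.
\end{proof}

\section{Dimensions two and three}\label{sec:low}

\begin{proof}[Proof of Theorem~\ref{thm:polya}{\rm(b)}]
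The function $\cN_s(k)$ is nonincreasing in $s$. It is also lower semicontinuous in $s$,
because on a fixed finite-dimensional subspace of $C_c^\infty(kB)$ the form depends
continuously on $s$. So it suffices to show that \eqref{eq:P} fails for small $\alpha$
and holds for some $\alpha<2$.

For the first statement we use the power function $u(x)=(1-|x|^2)_+^{1/2}$. Its Fourier
transform is a multiple of $|\xi|^{-(d+1)/2}J_{(d+1)/2}(|\xi|)$. For $\alpha<2$ the
Weber--Schafheitlin integral \cite[\S13.41]{Watson} gives
\[
 \lambda_1\leq\frac{\mathcal E(u)}{\int u^2}=R(\alpha):=
 \frac{2^\alpha\,\Gamma(2-\alpha)\,\Gamma(\frac{d+\alpha}2)\,\Gamma(\frac32)^2\,
 \Gamma(\frac d2+2)}
 {\Gamma(\frac{3-\alpha}2)^2\,\Gamma(\frac d2)\,\Gamma(\frac{d-\alpha}2+2)}.
\]
We have $R(0)=1$, and $R'(0)=0.479\ldots$ for $d=2$, $R'(0)=0.876\ldots$ for $d=3$. On
the other hand, $\log w_d^{-1/d}$ equals $0.693\ldots$ and $0.882\ldots$, respectively.
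Thus $\lambda_1<w_d^{-\alpha/d}$ for small $\alpha$. For $d=2$ this is the result of
\cite{KLS}, and for $d=3$ and $\alpha=0.1$ it can be read from the table in \cite{Dyda}.

For the second statement let $3/4\leq s<1$ and $\nu\geq0$. By the concavity of $x^s$ we
have $\psi_s(x)\geq x^{s-1}(x-1)$, so $Q_{s,\nu}\geq Q_{1,\beta}$ with
$\beta=\nu+s-1\geq-1/4$. The first part of the proof of Proposition~\ref{prop:index}
applies with $m=r^{2\beta+1}$ and with the Hankel transform as $\cF$. It gives
\begin{equation}\label{eq:crude}
 Z_{s,\nu}(k)\leq\#\{n:j_{\nu+s-1,\,n}<k\}.
\end{equation}

We take $s=3/4$ and count by rows as before. The sum \eqref{eq:M} now equals $2x^p/p!$,
where $p=1$ or $p=2$. For $d=2$ and $\ell=0$ the order is $-1/4$, and \eqref{eq:flps}
does not apply. However, $J_{-1/4}$ has at most one more zero in $(0,k)$ than $J_{3/4}$,
so this adds at most one to the count. For large $k$ the function $(h+\frac34)_+^p$ is
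convex, and therefore
\[
 \cN_{3/4}(k)\leq1+\frac2{p!}\int_{1/4}^\infty\big(h(t)+\tfrac34\big)_+^p\,dt
 =w_dk^d+\frac2{p!}\Big(a_p-\frac14+o(1)\Big)k^p,
\]
where $a_1=3/(4\pi)$ and $a_2=3/16$. Both numbers are smaller than $1/4$. Hence there is
$k_0$ such that \eqref{eq:PN} holds for all $k\geq k_0$ and all $s\geq3/4$.

For $k\leq k_0$ only finitely many Bessel zeros enter \eqref{eq:split} through
\eqref{eq:crude}. As $s\to1$, they tend to the square roots of the eigenvalues for
$\alpha=2$. These eigenvalues satisfy \eqref{eq:P} with strict inequality, by
\cite{FLPS}. So for $s$ close to $1$ the bound \eqref{eq:PN} holds for $k\leq k_0$ as
well.
\end{proof}

\end{document}
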